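\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\SR}{S^1\times\R^3}
\newcommand{\X}{\mathcal X}\newcommand{\DD}{\mathcal D}\newcommand{\ND}{\mathfrak D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\av}{av}\DeclareMathOperator{\re}{Re}

\title{The Nahm transform for calorons\\ with arbitrary symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Nahm transform is an equivalence between all $U(n)$ calorons (self-dual connections of finite action on $\SR$) and irreducible solutions to Nahm's equations over the circle with suitable matching conditions. Nothing is assumed about genericity, the holonomy at infinity, or rates of decay. The same holds for monopoles of finite energy. The main ingredient is an integral identity which gives an ADHM description of every self-dual connection on $\R^4$.
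\end{abstract}

\section{Introduction}

Nahm proposed in \cite{Nahm} that calorons should be classified by solutions to ordinary differential equations on a circle, much as instantons on $\R^4$ are classified by ADHM matrices \cite{ADHM}. The difficulty lies at finitely many points of that circle, determined by the holonomy of the caloron at infinity. There the relevant Dirac operators cease to be Fredholm, the rank of the matrices changes, and the solutions on the two sides must be matched.

For monopoles, the correspondence was established by Hitchin \cite{Hitchin} for $SU(2)$, with an analytic proof by Nakajima \cite{Nakajima}, and by Hurtubise and Murray \cite{HM} for generic monopoles with maximal symmetry breaking. For calorons, Charbonneau and Hurtubise \cite{CH}, building on work of Nye and Singer \cite{Nye,NS}, proved it for $SU(2)$. Their calorons have prescribed asymptotics, have distinct eigenvalues of the holonomy at infinity, and lie in the closure of a generic set. Takayama \cite{Takayama} extended this work to higher rank. Cherkis, Larra\'{\i}n-Hubach and Stern \cite{CLS} proved the analogous theorem on multi-Taub--NUT spaces, for generic holonomy at infinity. As noted in \cite{CN}, the residue at an end of an interval is a single irreducible representation in all these works.

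Less is known when eigenvalues coincide. Charbonneau and Nagy \cite{CN} construct monopoles with arbitrary symmetry breaking from Nahm data having reducible residues on both sides of a point as well as a jump, and they announce a study of the opposite direction. Our matching conditions are modelled on theirs. Cherkis and Stern \cite{CS} prove that every caloron or monopole has quadratic curvature decay and splits asymptotically into abelian pieces, with eigenvalues $\lambda+\beta/r+o(r^{-1})$. They leave open whether the error is $O(r^{-2})$.

Here we prove the equivalence, in both directions, for every rank and every holonomy, assuming only finite action (Theorem \ref{main}). We prove it for monopoles as well (Theorem \ref{monopoles}). In both cases the error in the eigenvalues turns out to be $O(r^{-2})$. In the setting of \cite{CH}, the restriction to the closure of the generic set disappears.

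The proof uses neither spectral curves nor the asymptotics of \cite{CS}. We lift the caloron to $\R^4$ and show that \emph{any} self-dual connection on $\R^4$ comes from a canonical ADHM operator between Hilbert spaces. For a caloron this is an ordinary differential operator, and the matching conditions describe its domain.

Several ingredients are borrowed. Kraan and van Baal \cite{KvB} construct calorons as instantons of infinite charge. The use of harmonic spinors together with bounded harmonic sections comes from the finite action theory \cite{CG,DK,KN}. The formulas for zero modes and their density in Section \ref{sec:closing} are classical for ADHM matrices \cite{CG,Osborn}. The closest precursor of Section \ref{sec:upstairs} is Li's infinite dimensional ADHM construction on bounded domains \cite{Li}.

In Section \ref{sec:fields}, we define the two kinds of objects and build a caloron from Nahm data. In Section \ref{sec:upstairs}, we treat arbitrary self-dual connections on $\R^4$. In Section \ref{sec:downstairs}, we impose periodicity and obtain Nahm data. In Section \ref{sec:closing}, we show that the two constructions undo each other. Section \ref{sec:consequences} deals with $SU(2)$ and with monopoles.

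\section{The two sides of the transform}\label{sec:fields}

\subsection{Calorons and Nahm data.}

Let $\sigma_j$ be the Pauli matrices, and put $e_0=1$, $e_j=-i\sigma_j$. Greek indices run over $0,\dots,3$, and $j$ runs over $1,2,3$. We identify $x=(x_0,\vec x)\in\R^4$ with the quaternion $\sum x_\mu e_\mu$, and write $r=|\vec x|$. For $m\in M_2(\C)$ and quaternions $a,a'$, one has
\begin{equation}\label{quat}
\begin{gathered}
\sum e_\mu^*me_\mu=2\tr m,\qquad \sum e_\mu ae_\mu=-2a^*,\\
\sum e_\mu\otimes ae_\mu a'=\sum a^*e_\mu a'^*\otimes e_\mu .
\end{gathered}
\end{equation}
Inner products are antilinear in the first variable.

\medskip
\noindent{\bf A- Calorons.}

A \emph{$U(n)$ caloron} is a unitary connection $\nabla$ on a rank $n$ bundle $E$ over $\SR=\R^4/(x\sim x+2\pi)$ whose curvature $F$ is in $L^2$ and is self-dual: $F_{01}=F_{23}$, and cyclically. Other periods are obtained by scaling. We denote by $h(\vec x)$ the parallel transport from $(0,\vec x)$ to $(2\pi,\vec x)$.

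\medskip
\noindent{\bf B- Nahm data on the circle.}

Let $K$ be a Hermitian bundle with a unitary connection $\nabla_z$ over a bounded open interval. For a triple $T=(T_1,T_2,T_3)$ of Hermitian endomorphisms, Nahm's equations are
\begin{equation}\label{nahm}
\nabla_zT=T\times T,\qquad (T\times T)_1=-i[T_2,T_3]\ \text{ and cyclically}.
\end{equation}
The skew adjoint matrices of \cite{CH} are the $-iT_j$. No condition has to be imposed on the poles of $T$, because of the next lemma. Its second half follows Kronheimer \cite{Kronheimer}.

\begin{lemma}\label{poles}
Let $T$ solve \eqref{nahm}, let $\lambda$ be an endpoint, and put $s=z-\lambda$. In a parallel unitary frame,
\[T_j=R_j/s+B_j+O(|s|^{1/2}),\]
where $R+R\times R=0$, so that $R$ defines a representation of $su(2)$, and each $B_j$ commutes with this representation.
\end{lemma}

\begin{proof}
Using the symmetry $T(s)\mapsto-T(-s)$, we may assume $s>0$. The characteristic polynomials of $T_1+iT_2$ and $T_2+iT_3$ are constant. It follows that $|T|^2\le C(1+|T\times T|)$. Otherwise a limit of $T/|T|$ would be a non-zero commuting triple for which these two matrices are both normal and nilpotent.

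Put $p(T)=\tr T_1(T\times T)_1$. Its gradient is $T\times T$, so $(|T|^2)'=6p$ and $p'=|T\times T|^2$. If $p$ is bounded as $s\to0$, so is $T$. If not, then $p\to-\infty$ and $p'\ge c|p|^{4/3}$ near $0$, whence $p=O(s^{-3})$. In both cases $sT$ is bounded.

As a function of $\log s$, the triple $A=sT$ follows the gradient flow of $\frac12|A|^2+p(A)$. The critical points are the representations $R$, and they form finitely many conjugacy classes. The Hessian at $R$ is $1+\mathcal L$, where $\mathcal L$ is the linearisation of $A\times A$. By the Clebsch--Gordan rule, on triples with values in a spin $\ell$ summand of $\operatorname{End}K$ the operator $\mathcal L$ has eigenvalues
\begin{equation}\label{eigen}
\ell,\qquad -1\ \ (\text{if }\ell>0),\qquad -\ell-1\ \ (\text{if }\ell\ge1),
\end{equation}
with multiplicities $2\ell+3$, $2\ell+1$, $2\ell-1$. The kernel of the Hessian thus has the dimension of the conjugacy class, so the function is Morse--Bott. Bounded trajectories therefore converge exponentially: $\beta:=sT-R=O(s^\delta)$ for some $R$ and some $\delta>0$.

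Now $s\beta'=(1+\mathcal L)\beta+\beta\times\beta$, and the positive eigenvalues of $1+\mathcal L$ are among $1,\frac32,2,\dots$. Variation of constants doubles $\delta$ until $\beta=O(s)$. One more step gives $\beta=sB+O(s^{3/2})$ with $B$ of spin $0$.
\end{proof}

\emph{Nahm data} consist of a finite non-empty set $\Lambda\subset\R/\Z$ of marked points, a solution $(K,\nabla_z,T)$ to \eqref{nahm} on each complementary interval, and matching data. The rank of $K$ depends on the interval and may be zero. At $\lambda\in\Lambda$, let $K_{\lambda\pm}$ be the limiting fibre from the side $\pm s>0$, with matrices $R^\pm,B^\pm$ as in Lemma \ref{poles}. The matching data at $\lambda$ are
\begin{itemize}
\item a Hermitian space $C_\lambda$, with isometric embeddings $\iota_\pm$ into the $su(2)$-invariant parts of $K_{\lambda\pm}$;
\item a finite dimensional Hermitian space $W_\lambda$ and a linear map $Q_\lambda\colon C_\lambda\otimes\C^2\to W_\lambda$.
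\end{itemize}
We require that, for some endomorphism $G_\lambda$ of $C_\lambda$,
\begin{equation}\label{jump}
\sum_j(\iota_+^*B_j^+\iota_+-\iota_-^*B_j^-\iota_-)\otimes\sigma_j+Q_\lambda^*Q_\lambda=G_\lambda\otimes1 .
\end{equation}
Taking the trace over $\C^2$ shows that $G_\lambda\ge0$.

We call the irreducible summands of $K_{\lambda\pm}\ominus\iota_\pm C_\lambda$ \emph{terminating}. The \emph{charges} at $\lambda$ are the following list of integers: $\pm d$ for each terminating summand of dimension $d$ in $K_{\lambda\pm}$, and $0$ repeated $\dim W_\lambda$ times. Let $n_\lambda$ be the length of this list. If $n_\lambda=0$, the solution continues smoothly through $\lambda$, and we add or erase such points freely. An isomorphism of Nahm data is a collection of unitary isomorphisms of $K$, $C_\lambda$, $W_\lambda$ respecting all the structure.

To define irreducibility we need some operators. Put $T_0=i\nabla_z$, $Y_\mu=T_\mu-x_\mu$, and
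\[M_x=\sum_jY_j\otimes\sigma_j,\qquad \ND_x=\sum_\mu Y_\mu\otimes e_\mu=i(\nabla_z+ix_0-M_x).\]
For any Hermitian triple $T$ and any section $\Phi$ of $K\otimes\C^2$,
\begin{equation}\label{pointwise}
|\ND_x\Phi|^2=\sum_\mu|Y_\mu\Phi|^2+\sum_j\ip{\Phi}{(\nabla_zT-T\times T)_j\otimes\sigma_j\,\Phi}-\frac d{dz}\ip{\Phi}{M_x\Phi}.
\end{equation}

Suppose that $T$ solves \eqref{nahm} on each interval. Let $H=L^2(K)$, and let $\DD$ be the space of smooth sections supported away from $\Lambda$. Let $V_{\max}$ be the space of $f\in H$ with $T_\mu f\in L^2$ on each interval, for all $\mu$. If $f\in L^2_1$, then $f-f(\lambda\pm)=o(|s|^{1/2})$, and $(f-f(\lambda\pm))/s\in L^2$ by Hardy's inequality. So $V_{\max}$ is the closed subspace of $L^2_1$ of sections with $su(2)$-invariant boundary values, and the $T_\mu\colon V_{\max}\to H$ are bounded. For $\Phi\in V_{\max}\otimes\C^2$, integrating \eqref{pointwise} gives
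\begin{equation}\label{green}
\|\ND_x\Phi\|^2=\sum_\mu\|Y_\mu\Phi\|^2+\sum_{\lambda,j,\pm}\pm\ip{\Phi(\lambda\pm)}{(B_j^\pm-x_j)\otimes\sigma_j\,\Phi(\lambda\pm)} .
\end{equation}

Given matching data, let $V$ be the space of $f\in V_{\max}$ such that $f(\lambda\pm)=\iota_\pm f(\lambda)$ for some $f(\lambda)\in C_\lambda$, at every $\lambda$. The $T_\mu$ are symmetric on $V$. Put $W=\bigoplus W_\lambda$ and $\X=(H\otimes\C^2)\oplus W$, and let $b\colon H\otimes\C^2\to\X$ be the inclusion. Define
\[\Delta_x\colon V\otimes\C^2\to\X,\qquad \Delta_x\Phi=\bigl(\ND_x\Phi,\,(Q_\lambda\Phi(\lambda))_\lambda\bigr).\]
By \eqref{jump} and \eqref{green}, the form $\|\Delta_x\Phi\|^2$ is $q_x\otimes1$, where
\[q_x(f)=\sum_\mu\|Y_\mu f\|^2+\sum_\lambda\ip{f(\lambda)}{G_\lambda f(\lambda)}.\]
The data are \emph{irreducible} if $q_x(f)>0$ for all $x$ and all non-zero $f\in V$. In other words, no joint eigenvector of the $T_\mu$ in $V$ has its boundary values killed by all the $G_\lambda$. This does not forbid direct sums.

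\subsection{From Nahm data to a caloron.}\label{sec:up}

Fix irreducible Nahm data. As $V\subset H$ is compact, $q_x^{1/2}$ is equivalent to the $L^2_1$ norm. Write $V\subset H\subset V^*$ as usual, and extend $Y_\mu$ by duality to a map $H\to V^*$. The operator $N_x\colon V\to V^*$ of the form $q_x$ is invertible, and
\[N_x=N_0-2\sum x_\mu T_\mu+|x|^2.\]
Let $g_x$ be its inverse, and write $g$ and $e_\mu$ also for $g\otimes1$ and $1\otimes e_\mu$. Then $\Delta_x^*\colon\X\to V^*\otimes\C^2$ is onto, and
\[\Pi_x=1-\Delta_xg_x\Delta_x^*\]
is the orthogonal projection onto $E_x:=\ker\Delta_x^*$. It is smooth in $x$, and we give $E$ the connection $\Pi\circ d$. Differentiating $Ng=1$ and $\Pi\Delta=0$, we find
\begin{equation}\label{derivatives}
\partial_\mu g=2gY_\mu g,\qquad \Pi\,\partial_\mu\Pi=\Pi be_\mu g\Delta^* .
\end{equation}

Let $U$ act by $e^{2\pi iz}$ on $H$ and by $e^{2\pi i\lambda}$ on $W_\lambda$. Then $\Delta_xU=U\Delta_{x+2\pi}$. So $U$ identifies $E_{x+2\pi}$ with $E_x$, and $E$ descends to $\SR$.

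\begin{proposition}\label{up}
The bundle $E$ is a caloron of rank $n=\sum n_\lambda$, with $|F|=O(r^{-2})$. The eigenvalues of $h(\vec x)$ are
\begin{equation}\label{holonomy}
\exp 2\pi i\Bigl(\lambda+\frac{\kappa}{2r}+O(r^{-2})\Bigr),
\end{equation}
where $\lambda$ runs over $\Lambda$ and $\kappa$ runs over the charges at $\lambda$.
\end{proposition}

\begin{proof}
\emph{Curvature.} We first show that, as an operator on $H$,
\begin{equation}\label{gbound}
\|g_x\|\le C(1+r^2)^{-1}.
\end{equation}
By continuity and periodicity we may take $r$ large. Lemma \ref{poles} gives $|T|\le r/2$ at distance at least $\epsilon=C'/r$ from $\Lambda$, and there $\sum_j|Y_jf|^2\ge r^2|f|^2/4$. On each remaining segment,
\[\int_0^\epsilon|f|^2\le2\int_\epsilon^{2\epsilon}|f|^2+2\epsilon^2\int_0^{2\epsilon}|Y_0f|^2 .\]
Hence $q_x(f)\ge cr^2\|f\|^2$, which is \eqref{gbound}. By \eqref{derivatives},
\[F_{\mu\nu}=\Pi b\,g\,(e_\mu e_\nu^*-e_\nu e_\mu^*)\,b^*\Pi .\]
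This is self-dual and $O(r^{-2})$. We also note that $\Delta g$ has norm $\|g\|^{1/2}$ on $H\otimes\C^2$, so that $\|\partial_\mu\Pi\|=O(r^{-1})$.

\emph{Rank.} We use Levinson's theorem \cite[Ch.~3, Thm~8.1]{CL} in the following form. If $A$ is a constant Hermitian matrix, the system $v'=(A/s+O(1))v$ has a basis of solutions $|s|^\nu(a+o(1))$, where $a$ runs over an eigenbasis of $A$ and $Aa=\nu a$.

If $(v,w)\in E_x$, then $(\nabla_z+ix_0+M_x)v=0$ on each interval. On an irreducible summand of dimension $d$, tensored with $\C^2$, the matrix $-\sum R_j\otimes\sigma_j$ has the eigenvalue $(d-1)/2$ with multiplicity $d+1$, and $-(d+1)/2$ with multiplicity $d-1$. So each summand contributes $d+1$ solutions that are $L^2$ near the endpoint. These solutions have limits, and the limits fill the invariant part of $K_{\lambda\pm}$ tensored with $\C^2$. Integrating by parts, the remaining condition for $(v,w)\in E_x$ is
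\begin{equation}\label{adjointjump}
\iota_+^*v(\lambda+)-\iota_-^*v(\lambda-)=iQ_\lambda^*w_\lambda ,
\end{equation}
which consists of $2\dim C_\lambda$ independent equations.

Cut each interval at its midpoint. The solutions $(v,w_\lambda)$ on the piece containing $\lambda$ form a space of dimension $\dim K_{\lambda-}+\dim K_{\lambda+}+n_\lambda$. The space $E_x$ is the kernel of the map which sends a collection of such solutions to its jumps at the midpoints. This map is onto, since $\Delta_x^*$ is onto and delta functions lie in $V^*$. Its target has dimension $\sum_\lambda(\dim K_{\lambda-}+\dim K_{\lambda+})$. Hence $\dim E_x=\sum n_\lambda$.

\emph{Holonomy.} Take $x_0=0$ and $r$ large. Let $\pi_\pm$ be the projections onto the $\pm1$ eigenspaces of $\sum x_j\sigma_j/r$. We write down $n$ model solutions.
\begin{itemize}
\item For a terminating summand of dimension $d$ in $K_{\lambda\pm}$, take $w=0$ and $v=|s|^{(d-1)/2}e^{-r|s|}a$ on the side $\pm s>0$. Here $a$ is the product of two highest weight vectors, or of two lowest weight vectors, for the axis $\vec x$, chosen so that $\pi_\mp a=a$.
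\item For $w\in W_\lambda$, take $v=\pm e^{-r|s|}\iota_\pm\pi_\mp(iQ_\lambda^*w)$ for $\pm s>0$.
\end{itemize}
Cut these off in fixed disjoint neighbourhoods of the marked points. They satisfy \eqref{adjointjump}, and before cutting off they solve the differential equation with $T$ replaced by $R/s$. So $\|\Delta_x^*\xi\|_{L^2}\le C\|\xi\|$ on their span, and hence $\|(1-\Pi)\xi\|\le Cr^{-1}\|\xi\|$. As the span has dimension $n$, the projection $\Pi'$ onto it satisfies $\Pi-\Pi'=O(r^{-1})$.

Normalise the models of the first kind, and orthonormalise those of the second. Let $\xi$ be one of the resulting basis vectors, with marked point $\lambda$ and charge $\kappa$, and put $\omega=e^{2\pi i\lambda}$. The mean of $s$ for the density $s^{d-1}e^{-2rs}$ on $s>0$ is $d/2r$. Direct integration thus gives
\begin{equation}\label{model}
(U-\omega)\xi=O(r^{-1}),\qquad \Pi'(U-\omega)\xi=\omega\frac{\pi i\kappa}{r}\,\xi+O(r^{-2}).
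\end{equation}

A parallel section $\eta(t)$ along $x+t$ has $\eta'=O(r^{-1})|\eta|$ and $\Pi_{x+t}\eta'=0$. So $\Pi_{x+2\pi}\eta'=O(r^{-2})|\eta|$ for $0\le t\le2\pi$. Integrating, we get on $E_x$
\[h=U\Pi_{x+2\pi}+O(r^{-2})=\Pi_xU+O(r^{-2}).\]
Moreover $\Pi_xU(1-\Pi_x)=U\Pi_{x+2\pi}(1-\Pi_x)=O(r^{-1})$. With \eqref{model}, these estimates give
\[(h-\omega)\Pi\xi=\Pi(U-\omega)\xi+O(r^{-2})=\omega\frac{\pi i\kappa}{r}\,\Pi\xi+O(r^{-2}).\]
The vectors $\Pi\xi$ form an almost orthonormal basis of $E_x$, and \eqref{holonomy} follows from Gershgorin's theorem.
\end{proof}

\section{Upstairs: self-dual connections on $\R^4$}\label{sec:upstairs}

In this section $(E,\nabla)$ is any smooth self-dual unitary connection of rank $n$ on $\R^4$, with no condition at infinity. We construct spaces and operators from it, and give them the same names as their counterparts in Section \ref{sec:fields}. The variable point is now $y$.

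On \emph{spinors}, that is sections of $E\otimes\C^2$, put $D=\sum e_\mu\nabla_\mu$ and $D^*=-\sum e_\mu^*\nabla_\mu$. Self-duality says that $D^*D=L:=\nabla^*\nabla$. A spinor $\psi$ is \emph{harmonic} if $D^*\psi=0$.

We view a section $\Xi$ of $E\otimes M_2(\C)$ as a pair of spinors, its columns, and its trace $\tr\Xi$ is a section of $E$. We identify such matrices isometrically with $\{\text{spinors}\}\otimes\C^2$ in such a way that $(1\otimes a)\Xi=\Xi a^*$ for quaternions $a$. For a section $u$ of $E$, we write $Du$ for the matrix $\sum\nabla_\mu u\otimes e_\mu$, so that $|Du|^2=2|\nabla u|^2$.

We use two standard consequences of Kato's inequality. The Dirichlet Green's kernel of $L$ on a ball is bounded by $(4\pi^2|y-y'|^2)^{-1}$. Also, $\|u/|y|\|\le\|\nabla u\|$ if $u$ vanishes on the boundary of the ball, and therefore
\begin{equation}\label{hardy}
\|\nabla u\|\le\bigl\||y|Lu\bigr\| .
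\end{equation}

\subsection{An integral identity.}

We study pairs $\xi=(\Xi,u)$ satisfying
\begin{equation}\label{pair}
D^*\Xi=0,\qquad Lu=2\tr\Xi .
\end{equation}
For $x\in\R^4$, put
\[\Theta_x\xi=\Xi\cdot(y-x)+Du .\]
For any $\Xi$ and $u$, the first identity in \eqref{quat} gives
\begin{equation}\label{three}
D^*\Theta_x\xi=(D^*\Xi)\cdot(y-x)+(Lu-2\tr\Xi)\otimes1 .
\end{equation}
In particular, $\Theta_x\xi$ is harmonic when \eqref{pair} holds.

\begin{lemma}\label{identity}
Let $\xi$ be a smooth solution to \eqref{pair} on a closed ball $\Omega$, and let $x$ be an interior point.

a) If $u=0$ on $\partial\Omega$, then
\[\int_\Omega\frac{|\Theta_x\xi|^2}{|y-x|^2}+4\pi^2|u(x)|^2=\int_\Omega|\Xi|^2 .\]

b) If $\Omega$ has centre $x$ and radius $\rho$, and $\av_\rho$ is the average over $\partial\Omega$, then
\begin{multline*}
\int_\Omega\Bigl(1-\frac{|y-x|^2}{\rho^2}\Bigr)\Bigl(\frac{|\Theta_x\xi|^2}{|y-x|^2}-|\Xi|^2\Bigr)+4\pi^2|u(x)|^2\\
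=4\pi^2\av_\rho|u|^2+\frac4{\rho^2}\re\int_\Omega\ip{u}{\tr\Xi}.
\end{multline*}
\end{lemma}

\begin{proof}
Take $x=0$. Since $D^*\Xi=0$ and $\sum\partial_\mu(y/|y|^2)e_\mu^*=2/|y|^2$, we have
\[\sum_\mu\nabla_\mu\frac{\tr(e_\mu^*\Xi y)}{|y|^2}=\frac{2\tr\Xi}{|y|^2}=\frac{Lu}{|y|^2}.\]
Put $\alpha_\mu=2\re\ip{u}{\tr(e_\mu^*\Xi y)}/|y|^2$ and $\partial^2=\sum\partial_\mu^2$. Expanding $|\Xi y+Du|^2$ gives
\[\frac{|\Theta_0\xi|^2}{|y|^2}-|\Xi|^2=\frac{2|\nabla u|^2-2\re\ip u{Lu}}{|y|^2}+\operatorname{div}\alpha=\frac{\partial^2|u|^2}{|y|^2}+\operatorname{div}\alpha .\]
We have $\partial^2|y|^{-2}=-4\pi^2\delta_0$, and $\alpha=O(|y|^{-1})$ has no flux at the origin. For a), integrate over $\Omega$, noting that $\alpha$, $|u|^2$ and $d|u|^2$ vanish on $\partial\Omega$. For b), integrate against $1-|y|^2/\rho^2$. Here $|y|^{-2}-\rho^{-2}$ is $4\pi^2$ times the scalar Green's function of $\Omega$, and $\sum y_\mu\alpha_\mu=2\re\ip u{\tr\Xi}$.
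\end{proof}

Let $H$ be the space of $L^2$ harmonic spinors on $\R^4$. Let $H'$ be the space of harmonic spinors for which
\[\|\psi\|_x^2:=\int\frac{|\psi|^2}{|y-x|^2}<\infty .\]
By interior elliptic estimates, the norms $\|\cdot\|_x$ are complete and mutually equivalent, and $H\subset H'$ continuously. Let $\X$ be the space of solutions to \eqref{pair} on $\R^4$ with $\Xi\in L^2$ and $u$ bounded. Let $W\subset\X$ be the subspace $\Xi=0$ of bounded harmonic sections.

For $\xi\in\X$, let $\rho\to\infty$ in Lemma \ref{identity}b). The last term tends to zero, because $\rho^{-2}1_\Omega$ tends weakly to zero in $L^2$. By monotone convergence, $\|\Theta_x\xi\|_x$ is finite and $\av_\rho|u|^2$ has a limit. This is also the limit of the averages of the bounded function $|u|^2$ over balls, so it is independent of $x$. We obtain, for every $x$,
\begin{equation}\label{norm}
\|\xi\|^2:=\|\Xi\|_{L^2}^2+4\pi^2\lim_{\rho\to\infty}\av_\rho|u|^2=\|\Theta_x\xi\|_x^2+4\pi^2|u(x)|^2 .
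\end{equation}
In particular this defines a Hermitian norm on $\X$.

\subsection{The ADHM description.}

\begin{theorem}\label{adhm}
a) For each $x$, the map $\xi\mapsto(\Theta_x\xi,2\pi u(x))$ is a unitary isomorphism from $\X$ onto $(H'\otimes\C^2,\|\cdot\|_x)\oplus E_x$.

b) There is an isometry $b$ from $H\otimes\C^2$ onto $W^\perp$ with $b^*(\Xi,u)=\Xi$. Moreover $\dim W\le n$.

c) The spaces $\ker\Theta_x$ form a smooth subbundle of $\R^4\times\X$. The map $\xi\mapsto2\pi u(x)$ identifies it, with its projected connection, with $(E,\nabla)$.
\end{theorem}

\begin{proof}
a) By \eqref{norm}, only surjectivity is in question. Take $x=0$, $\Psi\in H'\otimes\C^2$ and $a\in E_0$. On a ball $\Omega$ centred at $0$, solve the Dirichlet problem
\[L\varphi=2|y|^{-2}\tr(\Psi y^{-1})+4\pi^2a\,\delta_0 .\]
The first term on the right is $O(|y|^{-3})$. The bound on the Green's kernel gives $\varphi=O(|y|^{-2})$, and rescaled interior estimates give $\nabla\varphi=O(|y|^{-3})$. Put
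\[u=|y|^2\varphi,\qquad \Xi=(\Psi-Du)y^{-1}.\]
Away from $0$ we have $|y|^2L\varphi=Lu+2\tr(Du\,y^{-1})$, so $Lu=2\tr\Xi$. Then \eqref{three} gives $D^*\Xi=0$ away from $0$. As $\Xi=O(|y|^{-2})$ and $u=O(1)$, both equations hold across $0$ in the sense of distributions, and so $\Xi$ and $u$ are smooth. Comparing the coefficients of $\delta_0$ in $L(|y|^{-2}u)$ gives $u(0)=a$.

Lemma \ref{identity}a), applied at $0$ and at any other interior point $x'$, now yields
\[4\pi^2|u(x')|^2\le\int_\Omega|\Xi|^2\le\|\Psi\|_0^2+4\pi^2|a|^2 .\]
These bounds do not depend on $\Omega$. As $\Omega$ exhausts $\R^4$, a subsequence converges smoothly on compact sets to some $\xi\in\X$ with $\Theta_0\xi=\Psi$ and $u(0)=a$.

b) Given $\Xi\in H\otimes\C^2$, solve the Dirichlet problems $Lu_\Omega=2\tr\Xi$. By Lemma \ref{identity}a) the $u_\Omega$ are uniformly bounded, so a subsequence converges and gives $\xi=(\Xi,u)\in\X$. The same identity and Fatou's lemma show that the right side of \eqref{norm} is at most $\|\Xi\|^2$. Hence $\av_\rho|u|^2\to0$. It follows that $\xi\perp W$ and $\|\xi\|=\|\Xi\|$, and we set $b\Xi=\xi$.

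If $w_1,\dots,w_p$ are orthonormal in $W$, then $4\pi^2\sum|w_k(x)|^2\le n$ for all $x$, by a). Averaging over large spheres gives $p\le n$.

c) By elliptic estimates, $\xi\mapsto u$ is bounded from $\X$ to $C^k$ on compact sets, for all $k$. So the operator $\xi\mapsto2\pi u(x)$ depends smoothly on $x$. By a), its adjoint is an isometry from $E_x$ onto $\ker\Theta_x$. Under this identification, the projection of a constant vector $\xi$ is the section $2\pi u$.

If $\xi\in\ker\Theta_x$, this section has zero derivative at $x$ for the projected connection. It also has $\nabla u(x)=0$, since $Du(x)=(\Theta_x\xi)(x)=0$. Such sections give a frame near $x$, so the two connections agree at $x$.
\end{proof}

\begin{lemma}\label{dense}
The space $H$ is dense in $H'$.
\end{lemma}

\begin{proof}
Let $\psi\in H'$. Let $\chi$ be a cutoff equal to $1$ for $|y|\le\rho$ and to $0$ for $|y|\ge2\rho$, with $|d\chi|\le C/\rho$. Then $\epsilon:=\|D^*(\chi\psi)\|_{L^2}$ tends to zero as $\rho\to\infty$. A limit of Dirichlet solutions gives a spinor $\varphi$ with $L\varphi=D^*(\chi\psi)$. By \eqref{hardy} we have $\|\nabla\varphi\|\le2\rho\epsilon$. By the bound on the Green's kernel, $|\varphi|\le C\epsilon$ for $|y|\le\rho/2$.

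The first bound shows that $\chi\psi-D\varphi\in H$, and that the integral of $|\nabla\varphi|^2/|y|^2$ over $|y|\ge\rho/4$ is $O(\epsilon^2)$. For the integral over $|y|\le\rho/4$, apply Lemma \ref{identity}b) on $|y|\le\rho/2$, with $\Xi=0$ and $u$ a component of $\varphi$. The second bound shows that it is $O(\epsilon^2)$ as well. So $\chi\psi-D\varphi\to\psi$ in $H'$.
\end{proof}

The dual of $H'$ is therefore a subspace $V\subset H$. Let $q_x$ be the square of the norm on $V$ dual to $\|\cdot\|_x$, and let $\Delta_x\colon V\otimes\C^2\to\X$ be the adjoint of $\Theta_x$. Theorem \ref{adhm} gives, for $f\in V$ and $\zeta\in\C^2$,
\begin{equation}\label{adhmeq}
\|\Delta_x(f\otimes\zeta)\|^2=q_x(f)\,|\zeta|^2,\qquad \Delta_x=\Delta_0-b(1\otimes x).
\end{equation}
These are the ADHM equations. We can compute $\Delta_0$ on spinors that decay well. Let $P$ be the $L^2$ projection onto harmonic spinors.

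\begin{lemma}\label{compute}
If $\Phi\in H\otimes\C^2$ and $|y|\Phi\in L^2$, then $\Phi\in V\otimes\C^2$, and
\[\Delta_0\Phi=bP(\Phi y^*),\qquad \Theta_0b\Phi=P(\Phi y).\]
\end{lemma}

\begin{proof}
Integration against $\Phi$ is continuous on $H'\otimes\C^2$, so $\Phi\in V\otimes\C^2$. For $\xi\in\X$,
\[\ip{\Delta_0\Phi}{\xi}=\int\ip{\Phi}{\Xi y}+\int\ip\Phi{Du}.\]
In the last integral, insert the cutoff $\chi$ above and integrate by parts. As $D^*\Phi=0$ and $u$ is bounded, the result is at most $C\rho\|\Phi\|_{L^2(|y|\ge\rho)}$, which tends to zero. This proves the first formula.

Next, $b\Phi=(\Phi,u)$, where $u$ is a limit of Dirichlet solutions $u_\Omega$. Extended by zero, the $Du_\Omega$ are orthogonal to $H\otimes\C^2$, and they are bounded in $L^2$ by \eqref{hardy}. So $Du$ is in $L^2$ and $PDu=0$. Since $\Phi y+Du$ is harmonic, it equals $P(\Phi y)$.
\end{proof}

\section{Downstairs: from a caloron to Nahm data}\label{sec:downstairs}

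Now let $(E,\nabla)$ be a caloron, and apply Section \ref{sec:upstairs} to its lift to $\R^4$. The translation $(\tau\psi)(y)=\psi(y+2\pi)$ acts unitarily on $H$, $W$ and $\X$. It preserves $H'$ and $V$, and $\Delta_x\tau=\tau\Delta_{x+2\pi}$.

\subsection{Between the marked points.}

By Uhlenbeck's $\varepsilon$-regularity theorem \cite{Uhlenbeck}, the value of $|F|$ at the centre of a unit ball is bounded by a multiple of its $L^2$ norm on the ball, once that norm is small. So $F\to0$ at infinity.

The covariant derivative of $h$ is bounded by $C\int_0^{2\pi}|F|\,dx_0$. Each function $\tr h^k$ on $\R^3$ thus has its gradient in $L^2\cap L^\infty$. By Sobolev's inequality it is a constant plus a Lipschitz function in $L^6$, so it has a limit at infinity. The eigenvalues of $h$ therefore converge. Choose a finite set $\Lambda\subset\R/\Z$ such that $e^{2\pi i\Lambda}$ contains their limits, and also the eigenvalues of $\tau$ on $W$. Let $W_\lambda\subset W$ be the eigenspace for $e^{2\pi i\lambda}$.

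For $z\notin\Lambda$, consider $D_z=D+iz\colon L^2_1\to L^2$ on $\SR$. On all circles far from the origin, $\nabla_0+iz$ is uniformly bounded below. Since $F\to0$, the Weitzenb\"ock formulas show that $D_z$ and $D_z^*$ are bounded below on spinors supported near infinity. Hence $D_z$ is Fredholm. It is injective, since parallel $L^2$ sections vanish. So
\[P_z=1-D_z(D_z^*D_z)^{-1}D_z^*\]
is a smooth family of finite rank projections, onto $K_z:=\ker D_z^*$.

Conjugation by $\exp(\delta\sqrt{1+r^2})$ changes $D_z$ and $D_z^*$ by bounded operators of size $O(\delta)$. So, locally in $z$ and for small $\delta$, the family $P_z$ is also smooth on the exponentially weighted $L^2$ space. Thus $K$ has local frames which decay exponentially, together with their $z$-derivatives. Multiplication by $e^{-iy_0}$ identifies $K_z$ with $K_{z+1}$, so $K$ is a bundle over the complement of $\Lambda$ in the circle. We make the usual definitions
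\[\nabla_z=P_z\partial_z,\qquad T_0=i\nabla_z,\qquad T_j=P_z\,y_j .\]

The Bloch transform $f\mapsto\int_{\R/\Z}e^{izy_0}f(z)\,dz$ is unitary and intertwines the family $D_z^*$ with $D^*$. It therefore identifies $L^2(K)$ with $H$, and $P_z$ with $P$. It turns multiplication by $e^{2\pi iz}$ into $\tau$, and $i\partial_z$ into multiplication by $y_0$. So each $f\in\DD$ gives a spinor with $|y|f\in L^2$ and $P(y_\mu f)=T_\mu f$. By Lemma \ref{compute}, $\DD\subset V$, and
\begin{equation}\label{test}
\Delta_x=b\,\ND_x,\qquad \Theta_xb=\sum_\mu Y_\mu\otimes e_\mu^*\qquad\text{on }\DD\otimes\C^2 .
\end{equation}

\begin{proposition}
The triple $T$ solves Nahm's equations.
\end{proposition}

\begin{proof}
Let $f\in\DD$. By \eqref{adhmeq} and \eqref{test}, $\|\ND_x(f\otimes\zeta)\|^2$ is independent of the unit vector $\zeta$. Integrating \eqref{pointwise}, we get $\int\ip f{(\nabla_zT-T\times T)_jf}=0$ for every $j$ and every such $f$.
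\end{proof}

Lemma \ref{poles} and formula \eqref{green} now apply to $T$.

\subsection{At the marked points.}

\begin{proposition}\label{down}
There are matching data $(C_\lambda,\iota_\pm,W_\lambda,Q_\lambda)$, canonically determined by the caloron, for which the objects $V$, $\X$, $\Delta_x$ of Section \ref{sec:fields} coincide with those of Section \ref{sec:upstairs}. The resulting Nahm data are irreducible.
\end{proposition}

\begin{proof}
Let $\Phi\in V\otimes\C^2$. Pairing $\Delta_x\Phi$ with $b(\DD\otimes\C^2)$ and using the second formula of \eqref{test}, we get $b^*\Delta_x\Phi=\ND_x\Phi$ as distributions on each interval. Taking $\Phi=f\otimes\zeta$ for all $\zeta$, and using the linear independence of the $e_\mu$, we conclude that $V\subset V_{\max}$. Thus
\[\Delta_x=(\ND_x,Q)\colon V\otimes\C^2\to(H\otimes\C^2)\oplus W,\]
where $Q$ is independent of $x$ and commutes with $\tau$.

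On $\DD$ we have $Q=0$ and $q_x(f)=\sum\|Y_\mu f\|^2\le C\|f\|_{L^2_1}^2$. Since $V$ is complete, it contains every $L^2_1$ section with zero boundary values, and $Q$ vanishes on these sections. Therefore $V$ is the set of all $f\in V_{\max}$ whose boundary values lie in a certain subspace
\[C\subset\bigoplus_\lambda(K_{\lambda-}\oplus K_{\lambda+}),\]
and $Q$ factors through $C\otimes\C^2$.

The operator $\tau$ preserves $C$, and acts on the summands by the distinct scalars $e^{2\pi i\lambda}$. Hence $C=\bigoplus C_\lambda$ and $Q=\bigoplus Q_\lambda$, with $Q_\lambda\colon C_\lambda\otimes\C^2\to W_\lambda$. Let $\iota_\pm$ be the projections of $C_\lambda$ to $K_{\lambda\pm}$. They take $su(2)$-invariant values, because $V\subset V_{\max}$.

Let $f\in V$ have boundary value $c\in C_\lambda$ at $\lambda$, and zero at the other marked points. By \eqref{green} and \eqref{adhmeq}, the quantity
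\[\sum_{j,\pm}\pm\ip{\iota_\pm c}{(B_j^\pm-x_j)\iota_\pm c}\,\ip\zeta{\sigma_j\zeta}+|Q_\lambda(c\otimes\zeta)|^2\]
is independent of the unit vector $\zeta$, for every $x$. Its part linear in $x$ gives $|\iota_+c|=|\iota_-c|$. We take this common value as the norm on $C_\lambda$, so that the $\iota_\pm$ are isometric embeddings. The part independent of $x$ says that the $\sigma_j$-components of the left side of \eqref{jump} vanish, as required.

Finally, $q_x$ is the square of a norm on $V$, so the data are irreducible.
\end{proof}

\section{The two round trips}\label{sec:closing}

\subsection{Beginning with a caloron.}

Take the Nahm data of a caloron, and apply Section \ref{sec:up}. By Proposition \ref{down}, the result is the bundle $\ker\Delta_x^*=\ker\Theta_x$ with its projected connection, and $U=\tau$. Theorem \ref{adhm}c) identifies this bundle with the lift of the caloron. The identification commutes with $\tau$, so it descends to $\SR$.

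\subsection{Beginning with Nahm data.}

Take irreducible Nahm data, with the notation of Section \ref{sec:fields}, and let $E$ be their caloron. We put a tilde on the objects attached to $E$ in Sections \ref{sec:upstairs} and \ref{sec:downstairs}, except for $\Theta_x$ and $\tau$. For $\theta\in V^*\otimes\C^2$, define a section of $E\otimes M_2(\C)$ over $\R^4$ by
\[(Z\theta)(x)=\frac1{2\pi}\sum_\nu(\Pi_xbe_\nu g_x\theta)\otimes e_\nu .\]
By \eqref{quat}, $Z(a\theta)=(Z\theta)a^*$ for quaternions $a$. So $Z$ is the tensor product of the identity of $\C^2$ with a map from $V^*$ to spinors, which we also call $Z$.

\begin{lemma}\label{zeromodes}
For every $x$, the map $Z$ is an isometry from $V^*$, with the norm dual to $q_x^{1/2}$, into $(\tilde H',\|\cdot\|_x)$. It restricts to an isometry from $H$ into $\tilde H$.
\end{lemma}

\begin{proof}
By \eqref{derivatives} and $\Delta^*b=\sum Y_\gamma e_\gamma^*$,
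\[\nabla_\mu(\Pi be_\nu g\theta)=\sum_\gamma\Pi b\,(e_\mu e_\gamma^*+2\delta_{\mu\gamma})e_\nu\,gY_\gamma g\theta .\]
By \eqref{quat},
\[\sum_{\mu,\nu}(e_\mu e_\gamma^*+2\delta_{\mu\gamma})e_\nu\otimes e_\mu^*e_\nu=\sum_\nu\Bigl(\sum_\mu e_\mu e_\gamma^*e_\mu+2e_\gamma\Bigr)e_\nu\otimes e_\nu=0 .\]
Hence $D^*Z\theta=0$.

Next, \eqref{quat} gives $\sum e_\nu^*b^*\Pi be_\nu=4(1-\sum Y_\mu gY_\mu)$, and \eqref{derivatives} gives $-\partial^2g=8g(1-\sum Y_\mu gY_\mu)g$. Therefore
\[-\partial^2\ip\theta{g_x\theta}=4\pi^2|Z\theta(x)|^2 .\]
A non-negative superharmonic function on $\R^4$ is the sum of its Newtonian potential and a non-negative constant. Thus
\begin{equation}\label{riesz}
\ip\theta{g_x\theta}=\|Z\theta\|_x^2+c(\theta),\qquad c(\theta)\ge0 .
\end{equation}
The left side is the square of the dual norm, so $Z\colon V^*\to\tilde H'$ is bounded.

Now let $\theta\in\DD$. On $\DD$ we have $N_x=|x|^2-S_x$, where $S_x=2\sum x_\mu T_\mu-\sum T_\mu^2$ preserves $\DD$. Hence
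\[g_x\theta=|x|^{-2}\theta+|x|^{-4}S_x\theta+|x|^{-6}S_x^2\theta+|x|^{-6}g_xS_x^3\theta .\]
By \eqref{gbound}, this is $|x|^{-2}\theta+O(|x|^{-3})$ in $H$. So $c(\theta)=0$. Average \eqref{riesz} over the sphere $|x|=\rho$ and multiply by $\rho^2$. This gives
\[\|\theta\|^2+O(\rho^{-1})=\int\min(1,\rho^2/|y|^2)\,|Z\theta|^2 ,\]
and so $\|Z\theta\|_{L^2}=\|\theta\|$. Both assertions follow, as $\DD$ is dense in $H$ and in $V^*$.
\end{proof}

\begin{proposition}\label{back}
The Nahm data of $E$ are canonically isomorphic to the original data.
\end{proposition}

\begin{proof}
For $\xi\in\X$, put $u_\xi(y)=\Pi_y\xi/2\pi$ and $J\xi=(Zb^*\xi,u_\xi)$. By \eqref{derivatives}, $Du_\xi(y)$ is the value of $Z\Delta_y^*\xi$ at $y$. Since $\Delta_y^*=\Delta_x^*-(y-x)^*b^*$, we obtain
\begin{equation}\label{intertwine}
\Theta_xJ\xi=Z\Delta_x^*\xi .
\end{equation}
Both $Zb^*\xi$ and $Z\Delta_x^*\xi$ are harmonic, so \eqref{three} shows that $J\xi$ solves \eqref{pair}. Thus $J\xi\in\tilde\X$. By \eqref{norm} and Lemma \ref{zeromodes},
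\[\|J\xi\|^2=\ip{\Delta_x^*\xi}{g_x\Delta_x^*\xi}+\|\Pi_x\xi\|^2=\|\xi\|^2 .\]
So $J$ is an isometry, and $\tilde b^*J=Zb^*$.

We next show that $Z$ and $J$ are onto. By \eqref{intertwine} and equality of dimensions, $J$ maps $E_x$ onto $\ker\Theta_x$. By Theorem \ref{adhm}a), a pair $(\Xi,u)$ orthogonal to the image of $J$ therefore has $u=0$ everywhere. It then has $\tr\Xi=0$, by \eqref{pair}.

Suppose that $\psi\in\tilde H$ is orthogonal to $ZH$. Then $\tilde b(\psi\otimes\zeta)$ is orthogonal to the image of $J$, for all $\zeta$. So the matrix $\psi\otimes\zeta$ is traceless for all $\zeta$, and $\psi=0$. Thus $Z\colon H\to\tilde H$ is unitary. Any pair orthogonal to the image of $J$ has the form $(\Xi,0)$, with $\Xi$ orthogonal to $ZH\otimes\C^2$. It is therefore zero, and $J$ is unitary too.

It follows that $Jb=\tilde bZ$ and $JW=\tilde W$. By Lemmas \ref{dense} and \ref{zeromodes}, $Z\colon V^*\to\tilde H'$ is also unitary. Dualising, we get $ZV=\tilde V$, and \eqref{intertwine} becomes
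\[J\Delta_x=\tilde\Delta_xZ .\]
So $Z$ intertwines $T_\mu$ with $\tilde T_\mu$ on $V$, and $JQ=\tilde QZ$.

From the definitions, $ZU=\tau Z$ and $JU=\tau J$. Use a common set of marked points for the two sets of data. Then $JW_\lambda=\tilde W_\lambda$. Since $Z$ commutes with multiplication by $e^{2\pi iz}$, it is given by a measurable family of unitary maps $K_z\to\tilde K_z$. Apply $ZT_0=\tilde T_0Z$ to sections in $\DD$ that are parallel on a subinterval. This shows that the family is parallel, so it extends to the limiting fibres. As $ZV=\tilde V$, it carries $C_\lambda$ onto $\tilde C_\lambda$, compatibly with the $\iota_\pm$. This is the required isomorphism.
\end{proof}

\subsection{The equivalence.}

Both transforms carry isomorphisms to isomorphisms, and the identifications just constructed are natural. Together with Proposition \ref{up}, this proves the following theorem.

\begin{theorem}\label{main}
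A) For every $n\ge1$, the Nahm transforms are mutually inverse equivalences between
\begin{enumerate}
\item self-dual $U(n)$ connections of finite action on $\SR$;
\item irreducible Nahm data on the circle with $\sum n_\lambda=n$.
\end{enumerate}
In particular, they give a bijection between gauge classes and isomorphism classes, and they identify the automorphism groups.

B) The holonomy of any caloron has eigenvalues
\[\exp2\pi i\bigl(\lambda+\kappa/2r+O(r^{-2})\bigr),\]
where $\lambda$ runs over the marked points of its Nahm data and $\kappa$ runs over the $n_\lambda$ charges at $\lambda$.
\end{theorem}

We also recover the estimate $|F|=O(r^{-2})$ of \cite{CS}. The components of $\tr F$ are harmonic and in $L^2$, so $\det E$ is flat. By B), the structure group reduces to $SU(n)$ exactly when $\sum n_\lambda\lambda=0$ in $\R/\Z$.

\section{Two consequences}\label{sec:consequences}

\subsection{The case of $SU(2)$.}

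We rescale the calorons of \cite{CH} so that their parameter $\mu_0$ is $1$. A caloron of charge $(k,j)$ then has holonomy eigenvalues
\[\exp\bigl(\pm2\pi i(\mu_1-j/2r+O(r^{-2}))\bigr),\qquad 0<\mu_1<\tfrac12 .\]
Part B of the theorem in \cite[Sec.~5.3]{CH} says that the solutions to Nahm's equations described in \cite[Sec.~2.1]{CH} correspond to those calorons which lie in the closure of the generic set.

\begin{corollary}
Every $SU(2)$ caloron of charge $(k,j)$ is the transform of such a solution, and so lies in the closure of the generic set.
\end{corollary}

\begin{proof}
By Theorem \ref{main}A), it suffices to check that the Nahm data of the caloron satisfy the conditions of \cite{CH}. By Theorem \ref{main}B), the only marked points needed are $\pm\mu_1$, each with the single charge $\mp j$. By the index theorem of \cite{NS}, the rank of $K$ is $k+j$ on $(-\mu_1,\mu_1)$ and $k$ on the other interval.

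If $j=0$, there are no poles and $\dim W_\lambda=1$, so \eqref{jump} is the rank one jump of \cite{CH}. If $j>0$, then $W=0$, and there is one terminating summand, of dimension $j$, on the side of larger rank. By \eqref{jump}, the block of $T$ on $C_\lambda$ is continuous. The off-diagonal blocks are bounded and solve a linear equation $\beta'=(\mathcal L/s+O(1))\beta$ with spin $\ell=(j-1)/2$. By \eqref{eigen} and Levinson's theorem, they are $O(|s|^{(j-1)/2})$.

If $f\in V$ is a joint eigenvector of the $T_\mu$, then \eqref{jump} shows that $|Q_\lambda(f(\lambda)\otimes\zeta)|$ is independent of the unit vector $\zeta$. It vanishes, because $\dim W_\lambda\le1$. So irreducibility excludes all joint eigenvectors, as \cite{CH} requires.

Finally, the quaternionic structures of $E$ and $\C^2$ give a real structure on $K_0$ which commutes with $T(0)$. In a real orthonormal basis, the three matrices $T(0)$ are symmetric.
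\end{proof}

\subsection{Monopoles.}

A \emph{$U(n)$ monopole} is a self-dual connection invariant under all translations in $x_0$, with $F\in L^2(\R^3)$. We write $\nabla_0=\partial_0+\phi$, where $\phi$ is the Higgs field. \emph{Nahm data on the line} are defined as before, with $\Lambda\subset\R$ finite and with $K=0$ on the two unbounded intervals.

\begin{theorem}\label{monopoles}
The Nahm transforms are mutually inverse equivalences between
\begin{enumerate}
\item $U(n)$ monopoles of finite energy on $\R^3$;
\item irreducible Nahm data on the line with $\sum n_\lambda=n$.
\end{enumerate}
The eigenvalues of $i\phi$ are $\lambda+\kappa/2r+O(r^{-2})$, where $\lambda$ runs over $\Lambda$ and $\kappa$ runs over the charges at $\lambda$.
\end{theorem}

\begin{proof}
Section \ref{sec:upstairs} uses no symmetry. Elsewhere, replace $\tau$ by the group of translations $\tau_t$, and $U$ by the group $U_t$ acting by $e^{itz}$ on $H$ and by $e^{it\lambda}$ on $W_\lambda$. The changes are as follows.

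In Section \ref{sec:up}, we have $\Delta_xU_t=U_t\Delta_{x+t}$, so $E$ is a monopole. The field $i\phi$ is the compression to $E_x$ of the bounded self-adjoint generator of $U_t$. The holonomy computation, applied to $U_t$, gives the eigenvalues of $e^{-t\phi}$. For a small fixed $t$ we may take logarithms, and this gives the stated expansion.

In Section \ref{sec:downstairs}, the ordered eigenvalues of $i\phi$ are Lipschitz functions with gradient bounded by $C|F|$, so they converge at infinity as before. Let $\Lambda$ contain their limits and the weights of $\tau_t$ on $W$. Define $K_z$ using $D+iz$ on $\R^3$. As $\phi$ and $F$ are bounded, the Weitzenb\"ock formula gives $K_z=0$ for large $|z|$, hence on both unbounded intervals. The Fourier transform in $y_0$ replaces the Bloch transform, and the distinct characters $e^{it\lambda}$ split $C$ and $Q$.

In Section \ref{sec:closing}, the maps $Z$ and $J$ intertwine $U_t$ with $\tau_t$ for all $t$. So $Z$ again acts fibre by fibre, and the rest of the argument is unchanged.
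\end{proof}

\end{document}
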